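# The maximum likelihood threshold of a random graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every edge probability $p=p(n)$, the maximum likelihood threshold of $G(n,p)$ equals its generic completion rank with high probability. This settles a conjecture of Bernstein, Dewar, Gortler, Nixon, Sitharam and Theran, extends it to all densities, and gives a closed formula for the threshold of almost every graph. We also prove that for $d\ge100\log n$, a random graph with exactly $dn-\binom{d+1}2$ edges is rigid in $\mathbb R^d$ with high probability. This is an exact form of a conjecture of Krivelevich, Lew and Michaeli.

## 1. Introduction

The *maximum likelihood threshold* $\operatorname{mlt}(G)$ is the least number of samples for which the maximum likelihood estimate in the Gaussian graphical model on $G$ exists almost surely. The *generic completion rank* $\operatorname{gcr}(G)$ is $d+1$, where $d$ is the least dimension in which $G$ is independent in the generic rigidity matroid [9]. Uhler [24] proved $\operatorname{mlt}\le\operatorname{gcr}$. Blekherman and Sinn [3] showed that the gap can be arbitrarily large.

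The $d$-dimensional rigidity matroid on $n$ vertices has rank
$$M_d=dn-\binom{d+1}2=\binom n2-\binom{n-d}2.$$
We write "whp" for "with probability tending to 1".

### Previous results

Bernstein, Dewar, Gortler, Nixon, Sitharam and Theran proved $\operatorname{mlt}=\operatorname{gcr}$ when $\operatorname{gcr}\le4$ [1], and for small, nearly complete and low-degree graphs [2]. They expected equality for almost all graphs [2]. In [1] they conjectured it for $G(n,c/n)$ with $c$ fixed. They also conjectured that, when $\operatorname{gcr}\ge4$, equality is certified by global rigidity of the union of the circuits. Peled [19] determined $\operatorname{gcr}(G(n,c/n))$ away from the critical values of $c$, which gives the upper bound on $\operatorname{mlt}$.

Krivelevich, Lew and Michaeli [12] conjectured that for $p\gg\log n/n$, the graph $G(n,p)$ is whp rigid in dimension $(1-o(1))(1-\sqrt{1-p})n$. Peled and Peleg [20] proved this for $p=o(n^{-1/2})$. For larger $p$ it was known up to a constant factor [11, 13]. Haslegrave, Michaeli and Nixon [10] obtained exact results for complements of graphs of maximum degree two, with some exceptions.

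### New results

**Theorem 1.** For every $p=p(n)\in[0,1]$, whp $G=G(n,p)$ satisfies $\operatorname{mlt}(G)=\operatorname{gcr}(G)$. If $p\ge250\log n/n$ and $\bar e$ is the number of non-edges of $G$, then whp
$$\operatorname{mlt}(G)=\Big\lceil n+\tfrac12-\sqrt{2\bar e+\tfrac14}\,\Big\rceil .$$

Taking $p=1/2$ shows that the formula holds for almost all graphs.

**Theorem 2.** Let $100\log n\le d\le n-2$.

(a) Whp $G(n,M_d)$ is minimally $d$-rigid.

(b) Whp $G(n,M_d+k)$ is globally $d$-rigid, where $k=3d$ if $d=o(n)$, $k=\lceil\log n\rceil$ if $d/n\to\rho\in(0,1)$, and $k=1$ if $n-d=o(n)$.

No graph with fewer than $M_d$ edges is $d$-rigid. So (a) proves the Krivelevich–Lew–Michaeli conjecture with no error term.

**Theorem 3.** Let $np\le250\log n$ and $G=G(n,p)$. Whp, if $\operatorname{gcr}(G)=d+2\ge4$, then the union of the $d$-circuits of $G$ is globally $d$-rigid.

Theorems 1 and 3 prove both conjectures of [1] described above, including at critical $c$. The worst-case complexity of computing $\operatorname{mlt}$ remains open.

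### Method

The main step for Theorem 2 is that adding *any* $\varepsilon n^2$ edges to a nearly critical random graph makes it rigid. Hence a flexible random graph has a small closure, and its next edge rarely creates a circuit. But circuits are large, so the last edge of a dependent random graph often lies in one. Comparing these two facts gives the exact threshold.

We borrow the use of closures from [15, 20], block specializations from the rigid partitions of [12], symmetry and sharp thresholds from coding theory [14], pinning from [4], random orderings from [25], and neighbourhood affine rigidity from [7].

## 2. Linear algebra

Put $r=d+1$. A *pattern* $\Gamma$ is a set of pairs from a vertex set $V$, with loops allowed. Let $P\in\mathbb R^{V\times r}$ be generic, with rows $P_v$. A *flex* is a matrix $Q\in\mathbb R^{V\times r}$ such that
$$N(Q)=PQ^T+QP^T$$
vanishes on $\Gamma$. Let $f_r(\Gamma)$ be the dimension of the flex space. Specializing $P$ cannot decrease this dimension.

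A vector is *linear on $X\subseteq V$* if it agrees on $X$ with a vector of the column space $\operatorname{col}P$. A matrix or subspace is linear on $X$ if all its columns or elements are.

For a graph $G$ we use the pattern $G^\circ$ consisting of its edges and all loops. A *stress* is a symmetric matrix $\Omega$ supported on $G^\circ$ with $\Omega P=0$. Let $K(G)$ be the common kernel of all stresses.

Scaling rows turns $P$ into $(\mathbf 1,x)$, with $x$ a generic configuration in $\mathbb R^d$, and turns stresses into the usual equilibrium stress matrices. Hence a pair $vw$ lies in the rigidity closure $\operatorname{cl}(G)$ exactly when $N(Q)_{vw}=0$ for every flex. The graph is $d$-rigid exactly when every flex is *trivial*, meaning $Q=PS$ with $S$ skew-symmetric. Otherwise it is *flexible*.

We use the following known facts.

**(F1)** [1] If $G$ has a globally $d$-rigid subgraph on at least $d+2$ vertices, then $\operatorname{mlt}(G)\ge d+2$.

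**(F2)** [5, 8] A graph on at least $d+2$ vertices is globally $d$-rigid if and only if $K(G)=\operatorname{col}P$. Every stress of a generic framework is a stress of every equivalent framework in $\mathbb R^d$.

**(F3)** [23] If $G-v$ is $d$-rigid for every $v$, then $G$ is globally $d$-rigid. As Jordán observed, it follows that $(d+1)$-rigid graphs are globally $d$-rigid.

**(F4)** (Standard; see [26].) The 0- and 1-extension operations preserve independence, and circuits have minimum degree at least $d+1$. A vertex with $d$ neighbours in a clique of $\operatorname{cl}(G)$ extends that clique. Two cliques of $\operatorname{cl}(G)$ lie in a common clique if they share $d$ vertices, or if their private parts are joined by $\binom{d+1}2$ disjoint edges.

All the spaces below have locally constant dimension at a generic $P$. Their elements therefore extend to smooth families, which we may differentiate.

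**Lemma 4.** If $y\in K(G)$, then $yy^T-N(Q)$ vanishes on $G^\circ$ for some $Q$. The columns of any such $Q$ lie in $K(G)$. In particular, the columns of flexes lie in $K(G)$.

*Proof.* Such a $Q$ exists because $yy^T$ is orthogonal to every stress. Take a stress $\Omega$ and differentiate $\Omega P=0$ and $\Omega y=0$ in an arbitrary direction $P'$. This gives $\Omega'P=-\Omega P'$ and $y^T\Omega'y=0$. Since $\Omega'$ is supported on $G^\circ$,
$$0=\langle\Omega',yy^T-N(Q)\rangle=2\operatorname{tr}(Q^T\Omega P').$$
Thus $\Omega Q=0$. ∎

For a symmetric matrix $N$, put $i(N)=\dim(\operatorname{col}N+\operatorname{col}P)-r$. This is also the dimension of the image of $D=(\operatorname{col}P)^\perp$ in $\mathbb R^n/\ker N$.

**Lemma 5.** Let $N$ be symmetric of rank $L$, with at most $\Delta$ nonzero entries per column, and let $i=i(N)$. Then
$$(L-i)(n-r-i)\le L\Delta.$$
If $N=N(Q)$, then $i\le\min(r,L/2)$.

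*Proof.* The space $\operatorname{col}N$ is spanned by $L$ columns. It thus belongs to one of finitely many families of subspaces, defined over $\mathbb Q$, of dimension at most $L\Delta$. The $r$-spaces meeting a fixed $L$-space in dimension $L-i$ have codimension $(L-i)(n-r-i)$. Genericity of $P$ gives the inequality.

If $N=N(Q)$, then $\operatorname{col}N\subseteq\operatorname{col}P+\operatorname{col}Q$, so $i\le r$. Also $D$ is totally isotropic for $N$, so $i\le L/2$. ∎

**Lemma 6.** Let $V_1,\dots,V_k$ be disjoint sets covering all but $u$ vertices. Then
$$f_{ks}(\Gamma)\le\sum_{i<j}f_s(\Gamma[V_i,V_j])+s|V|+uks,$$
where $\Gamma[V_i,V_j]$ is the bipartite pattern between $V_i$ and $V_j$.

*Proof.* Split the columns into $k$ blocks of width $s$. Specialize $P$ so that its rows in $V_i$ are generic in block $i$ and zero elsewhere. Let $Q_{ij}$ be the part of $Q$ in rows $V_i$ and block $j$. The constraints between $V_i$ and $V_j$ say exactly that $(Q_{ij},Q_{ji})$ is a flex of $\Gamma[V_i,V_j]$. Discard all other constraints. ∎

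The next lemma converts an approximate count of flexes into exact structure in a lower dimension.

Let $W(P)$ be the span of the columns of all flexes, and let $W_X(P)$ be its projection to $\mathbb R^X$. For generic $P$ of width $\ell$, where $2\le\ell\le|X|$, write
$$\dim W_X(P)=\ell+j_X(\ell).$$
The trivial flexes show that $j_X(\ell)\ge0$.

**Lemma 7.**

(a) We have $f_{\ell+1}-f_\ell\ge\ell+j_V(\ell)$. If $\Gamma$ is bipartite with sides $X,Y$, then $f_{\ell+1}-f_\ell\ge2\ell+j_X(\ell)+j_Y(\ell)$.

(b) Let $2\le r<R$ and $0<h\le\min\{(R-r)/2-1,\ |X|-R\}$. Suppose that
$$\sum_{\ell=r}^{R-1}j_X(\ell)<h(R-r)/2.$$
Then every flex of width $r$ is linear on a subset of $X$ of size at least $|X|-h$.

*Proof.* (a) Append a generic column $x$ to $P$. The flexes of $(P,x)$ with last column zero are the matrices $(Q,0)$ with $Q$ a flex of $P$. Differentiating a flex in the direction $P'=xa^T$ shows that
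$$x(Qa)^T+(Qa)x^T+PQ'^T+Q'P^T$$
vanishes on $\Gamma$. So $(Q',Qa)$ is a flex of $(P,x)$, and every element of $W(P)$ occurs as a last column.

In the bipartite case, use the direction $x_Ya^T$, where $x_Y$ is $x$ with its entries outside $Y$ set to zero. This produces the last column $(Qa)_X$. By symmetry, all of $W_X\oplus W_Y$ occurs.

(b) We have $W_X(P,x)\supseteq W_X(P)+\langle x|_X\rangle$. Thus $j_X$ is nondecreasing until $W_X=\mathbb R^X$.

Put $\ell_0=\lfloor(r+R)/2\rfloor$. If $j_X(\ell_0)\ge h$, then $j_X\ge h$ on $[\ell_0,R)$, contrary to the hypothesis. So $j_X(\ell_0)<h\le\ell_0-r$, and some $\ell\in[r,\ell_0)$ has $j_X(\ell+1)=j_X(\ell)<h$. At this width,
$$W_X(P,x)=W_X(P)+\langle x|_X\rangle ,$$
and the natural map $\tau:\mathbb R^V\to\mathbb R^X/W_X(P)$ has rank at least two.

Let $y(P)$ be a smooth section of $W_X$. The space $W$ is unchanged by invertible column operations, so $W_X(P+sxa^T)\subseteq W_X(P,x)$. Therefore the derivative $\partial y(xa^T)$, taken modulo $W_X(P)$, is a multiple of $\tau x$ for generic $x$.

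A linear map that is pointwise proportional to a map of rank at least two is a scalar multiple of that map. Hence there is a linear form $\lambda$ such that, for all $x$ and $a$,
$$\partial y(xa^T)\equiv\lambda(a)\,x|_X\pmod{W_X(P)}.$$

Scaling row $v$ of $P$ scales coordinate $v$ of $W_X$. Thus $\partial y(e_vP_v^T)\equiv y_ve_v$. Comparing the two formulas gives $y_v=\lambda(P_v)$ for all $v\in X$ outside
$$J=\{v:e_v\in W_X(P)\}.$$
The proper subspace $W_X(P)$ contains both $\mathbb R^J$ and the generic space $\operatorname{col}P|_X$, so $|J|\le j_X(\ell)<h$. This proves the conclusion at width $\ell$.

Now let $Q$ be a flex of a generic $P$ of width $r$. Append $\ell-r$ columns $P_1$, generic over $P$ and $Q$, and apply the result to $(Q,0)$. On a set $X\setminus J$ of size greater than $\ell$, the columns of $Q$ lie in $\operatorname{col}(P,P_1)$. Genericity of $P_1$ forces them to lie in $\operatorname{col}P$ there. ∎

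## 3. Adding arbitrary edges to a nearly critical graph

By passing to subsequences, it suffices to treat three regimes:

- *sparse*: $100\log n\le d=o(n)$;
- *dense*: $d/n\to\rho\in(0,1)$;
- *nearly complete*: $n-d=o(n)$.

Sections 3 and 4 treat the first two. Write $M=M_d$. Put $\eta=n^{-4}$ in the sparse regime and $\eta=e^{-\sqrt n}$ in the dense regime.

Let $m=(1+o(1))M$. Chernoff and union bounds give the following properties of $G(n,m)$ with probability $1-O(\eta)$.

**(S)** In the sparse regime, all degrees lie in $[3d/2,3d]$, and every nonempty set of $k\le n/100$ vertices spans fewer than $dk/4$ edges.

**(D)** In the dense regime, put $\pi=1-(1-\rho)^2$. All degrees are $(\pi+o(1))n$, and $e(X,Y)=\pi|X||Y|+o(n^2)$ uniformly over disjoint $X,Y$.

**Proposition 8.** Fix $\varepsilon>0$. With probability $1-O(\eta)$, every graph $G'\supseteq G(n,m)$ on the same vertices with at least $m+\varepsilon n^2$ edges is $d$-rigid.

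### 3.1 The dense regime

For $s<b$, bipartite patterns $Z\subseteq[b]\times[b]$ form a linear matroid with rank function $\operatorname{rk}Z=2bs-f_s(Z)$. Put $\sigma=s/b$ and $\pi_1=1-(1-\sigma)^2$. The full rank is $2bs-s^2=\pi_1b^2$. Every row or column met by a circuit contains at least $s+1$ of its cells.

**Lemma 9.** If $|Z|=zb^2$, then
$$b^{-2}\operatorname{rk}Z\ge\pi_1z+\tfrac12\sigma(1-\sigma)^2z(1-z).$$

*Proof.* Order the rows and columns independently at random. Keep a cell of $Z$ if it is among the first $s$ cells of $Z$ in its row or in its column. The kept cells are independent, since the last cell in the last row of a circuit is never kept.

Let $x_i$ and $y_j$ be the densities of $Z$ in row $i$ and column $j$. A cell $(i,j)\in Z$ is discarded with probability
$$(1-\sigma/x_i)_+(1-\sigma/y_j)_+\le(1-\sigma)^2\big(1-\tfrac\sigma2(2-x_i-y_j)\big).$$
Here we used $(1-\sigma/x)_+\le(1-\sigma)(1-\sigma(1-x))$. Sum over $Z$ and apply the Efron–Stein inequality to the indicator of $Z$:
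$$\frac1b\sum_ix_i(1-x_i)+\frac1b\sum_jy_j(1-y_j)\ge z(1-z).\qquad∎$$

For a graphon $U$, let $B(b,U)$ be the bipartite $U$-random graph with $b$ vertices on each side. Its vertices receive independent uniform labels in $[0,1]$, and labels $x,y$ on opposite sides are joined with probability $U(x,y)$.

**Lemma 10.** There is $\rho'\in(\rho,1)$, depending only on $\rho$ and $\varepsilon$, with the following property. Suppose $U\ge\pi$ almost everywhere, $\int U\ge\pi+2\varepsilon$, and $\gamma>0$. Then there are arbitrarily large $b$ such that, with $s=\lfloor\rho'b\rfloor$,
$$\mathbb E f_s(B(b,U))\le s^2+\gamma b^2.$$

*Proof.* Let $a=\rho(1-\rho)^2/4$. Choose $\rho'$ so close to $\rho$ that, for large $b$, we have $\pi_1-\pi\le a\varepsilon$ and $\sigma(1-\sigma)^2/2\ge a$.

Changing one edge changes the rank by at most one. At a cost of $\gamma b^2/3+o(b^2)$, we may therefore average $U$ over a fixed fine $q\times q$ grid and take exactly $b/q$ vertices of each type on each side. The cells $e$ then have probabilities $w_e\ge\pi$, constant on each of $q^2$ blocks, with average at least $\pi+2\varepsilon$.

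For $\lambda\in[0,1]$, let $B_\lambda$ contain each cell $e$ independently with probability $\lambda w_e$. Put
$$\theta_e(\lambda)=\Pr\big(e\in\operatorname{cl}(B_\lambda-e)\big).$$
This depends only on the block of $e$. The event is increasing, and under its symmetries every other cell has an orbit of size at least $b/q-1$.

We use the Bourgain–Kahn–Kalai–Katznelson–Linial inequality in the form given in [6]: if an increasing event in a product space has probability $\theta$ and all influences at most $\delta$, then its total influence is $\Omega(\theta(1-\theta)\log(1/\delta))$. If some influence exceeds $b^{-1/2}$, its orbit alone contributes $\Omega(\sqrt b)$. In either case, Russo's formula gives
$$\theta_e'=\Omega\big(\theta_e(1-\theta_e)\log b\big).$$
Hence $\int_0^1\theta_e(1-\theta_e)\,d\lambda\to0$. Along a subsequence of $b$, each of these $q^2$ monotone functions converges to a zero–one step function.

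Choose $[\lambda_1,\lambda_2]\subset(1-\gamma/3,1)$ containing none of the jumps. Let $Z$ be the union of the blocks whose limit on this interval is 1. Write $w(Z^c)=\sum_{e\notin Z}w_e$. Uniformly on the interval,
$$\frac{d}{d\lambda}\mathbb E\operatorname{rk}B_\lambda=\sum_ew_e(1-\theta_e)=w(Z^c)+o(b^2).$$
In expectation, only $o(b^2)$ edges of $B_\lambda$ outside $Z$ lie in circuits. Thus
$$\mathbb E\operatorname{rk}B_\lambda=\mathbb E\operatorname{rk}(B_\lambda\cap Z)+\lambda w(Z^c)+o(b^2).$$
So $\mathbb E\operatorname{rk}(B_\lambda\cap Z)$ increases by only $o(b^2)$ across the interval.

On the other hand, extending a basis of $B_{\lambda_1}\cap Z$ to a basis of $Z$ shows that this increase is at least
$$\pi(\lambda_2-\lambda_1)\big(\operatorname{rk}Z-\mathbb E\operatorname{rk}(B_{\lambda_1}\cap Z)\big).$$
Consequently
$$\mathbb E\operatorname{rk}B_1\ge\operatorname{rk}Z+w(Z^c)-\gamma b^2/3-o(b^2).$$

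Finally, with $z=|Z|/b^2$, Lemma 9 gives
$$b^{-2}\big(\operatorname{rk}Z+w(Z^c)\big)\ge\pi_1z+az(1-z)+\pi(1-z)+(2\varepsilon-z)_+\ge\pi_1.$$
For the last inequality, use $az\ge\pi_1-\pi$ when $z\ge\varepsilon$, and use the last term when $z<\varepsilon$. ∎

*Proof of Proposition 8, dense regime.* We show that (D) suffices. Otherwise there is a sequence of flexible graphs $G'$ as in the statement. By compactness [16], a subsequence converges to a graphon $U$. By (D) and the edge count, $U\ge\pi$ and $\int U\ge\pi+2\varepsilon$.

Take $\rho'$ from Lemma 10. Fix
$$0<\beta<\tfrac14\min(\rho'-\rho,\ 1-\rho',\ \pi-\rho),\qquad\gamma=\beta(\rho'-\rho)/4,$$
and take a large $b$ from that lemma. Choose $k=\lfloor n/b\rfloor$ disjoint random $b$-sets, and put $R=ks$. The bipartite graph between any two of these sets converges in law to $B(b,U)$. Lemma 6 gives
$$f_R(G'^\circ)\le R^2/2+\gamma n^2/2+o(n^2).$$
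Since $f_r\ge\binom r2$, Lemma 7(a) gives $\sum_{\ell=r}^{R-1}j_V(\ell)\le\gamma n^2$. By Lemma 7(b), each flex $Q$ of width $r$ equals $PS$ outside a set $J$ of at most $\beta n$ vertices, for some matrix $S$.

Every vertex has at least $r$ neighbours outside $J$. The edge equations outside $J$ therefore give $(S+S^T)P_v=0$ for all $v\notin J$, so $S$ is skew. Each row of the flex $Q-PS$ is now orthogonal to $r$ rows of $P$. Hence $Q=PS$, and $G'$ is rigid, a contradiction. ∎

### 3.2 The sparse regime

**Lemma 11.** There is $\alpha=\alpha(\varepsilon)\in(0,1/2)$ such that, if $r=o(n)$ and $n$ is large, every flex of a graph with at least $\varepsilon n^2$ edges is linear on some set of $\lceil\alpha n\rceil$ vertices.

*Proof.* Fix $b\ge2$ such that a random bipartite graph with sides of size $b$ and any edge probability at least $\varepsilon$ has at most $1.01$ components in expectation.

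The regularity and counting lemmas [16] give a pair $(X,Y)$ with $|X|=|Y|=Rb$ and $R=\Omega_\varepsilon(n)$, in which a random $b\times b$ subgraph has at most $1.02$ components in expectation. Let $\Gamma$ be the bipartite pattern of this pair.

For a bipartite pattern, $f_1$ is the number of components. Partition $X$ and $Y$ randomly into $b$-sets $X_i$ and $Y_i$. Lemma 6, with $V_i=X_i\cup Y_i$ and $s=1$, gives $f_R(\Gamma)\le1.02R^2+O(n)$. By Lemma 7(a), $\sum_{\ell=2}^{R-1}j_X(\ell)\le0.03R^2$. Apply Lemma 7(b) with $h=R/8$. ∎

We can couple $m$ independent uniform pairs so that they all lie in $G(n,m)$. Reserve $m_2=\lfloor\alpha m/4\rfloor$ of them, and let $G_1$ be formed by the other $m_1$. For large $n$,
$$m_1(1+\alpha)\ge(1+\alpha/3)rn.\tag{1}$$
Let $\varphi(A)$ be the dimension of the space of flexes of $G_1$ that vanish on $A$.

**Lemma 12.** With probability at least $1-e^{-n}$, we have $\varphi(A)=o(rn)$ uniformly over sets of size $\lceil\alpha n\rceil$.

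*Proof.* Let $g(a)=\mathbb E\varphi(A)$ for $|A|=a$. Changing one sampled pair changes $\varphi(A)$ by at most one. McDiarmid's inequality and a union bound show that, with probability at least $1-e^{-n}$,
$$|\varphi(A)-g(|A|)|\le r^{2/3}n\quad\text{for all }A.\tag{2}$$

Among flexes vanishing on $A$, let $F_v$ be the space of values of $Q_v$, and $F_{vw}$ the space of values of $(Q_v,Q_w)$. For distinct $v,w\notin A$,
$$g(a)-2g(a+1)+g(a+2)=\mathbb E(\dim F_v+\dim F_w-\dim F_{vw})\ge0.$$
So $g$ is convex. Its slopes lie in $[-r,0]$, and $g(n)=0$.

Suppose that $g(\lceil\alpha n\rceil)=\Omega(rn)$ along a subsequence. The second differences sum to at most $r$. Hence some $a=\alpha n+O(\sqrt{rn})$ has second difference $o(1)$, and still $g(a)=\Omega(rn)$.

Fix $A$ of this size and put $A^+=\{v:F_v=0\}$. Then $\varphi(A^+)=\varphi(A)$. Convexity gives $g(a')\le g(a)(n-a')/(n-a)$ for $a'\ge a$. So (2) forces $|A^+|=a+o(n)$ whp.

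For a fresh random pair $vw$, whp $F_{vw}=F_v\oplus F_w$. In that case its constraint is redundant only if $P_w\perp F_v$ and $P_v\perp F_w$. If $v\notin A^+$, fewer than $r$ vertices $w$ satisfy $P_w\perp F_v$. So a fresh pair lowers $\varphi(A)$ with probability at least $1-\alpha^2-o(1)$.

Each earlier pair, when it was added, had at least this probability of lowering the dimension. Therefore $m_1(1-\alpha^2-o(1))\le r(n-a)$, contradicting (1). ∎

*Proof of Proposition 8, sparse regime.* For each set $A$ of size $\lceil\alpha n\rceil$, the flexes of $G_1$ that are linear on $A$ form a space of dimension at most $r^2+\varphi(A)=o(rn)$.

Impose the reserved pairs one at a time. As long as some surviving $N(Q)$ is nonzero on more than $10^{-4}n^2$ pairs, the next pair lowers the dimension with probability at least $10^{-4}$. The probability that such a $Q$ survives to the end is $e^{-\Omega(rn)}$. We can thus take a union bound over $A$.

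Now let $Q$ be a flex of $G'$. By Lemma 11 and the preceding paragraph, $N(Q)$ is nonzero on at most $10^{-4}n^2$ pairs. Delete the at most $n/500$ vertices whose columns have more than $n/10$ nonzero entries. On the remaining $n'$ vertices, $N(Q)=0$, since otherwise Lemma 5 would give $(n'-2r)/2\le n/10$.

After subtracting a trivial flex, the set $B=\{v:Q_v\ne0\}$ has size at most $n/500$. A vertex of $B$ has at most $d$ neighbours outside $B$. By (S), it has at least $d/2$ neighbours inside $B$ in $G(n,m)$. This contradicts (S) unless $B$ is empty. ∎

## 4. Theorem 2 in the sparse and dense regimes

Let $G_m$ be the random graph process, with edges $e_1,e_2,\dots$. Put $u_m=\Pr(G_m\text{ is flexible})$.

### Rigidity

Let $M\le m\le M+n$. There is a constant $a>0$ such that, with probability $1-O(\eta)$, every circuit of $G_m$ has at least $am$ edges. In the dense regime this follows from the minimum degree of a circuit. In the sparse regime, (S) also forces a circuit to have more than $n/100$ vertices.

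If $G_m$ is flexible, then it contains a circuit, because $m\ge M$. Given $G_m$, its last edge is uniform among its edges. So
$$\Pr\big(G_m\text{ is flexible and }e_m\in\operatorname{cl}(G_{m-1})\big)\ge au_m-O(\eta).$$

The closure of a flexible graph is flexible. By Proposition 8 applied to $G_{M-1}$, outside an event of probability $O(\eta)$, a flexible $G_{m-1}$ has at most $\varepsilon n^2$ non-edges in its closure. It has $\Omega(n^2)$ non-edges in total. The probability above is therefore at most $O(\varepsilon)u_{m-1}+O(\eta)$.

Hence for every fixed $\theta>0$,
$$u_m\le\theta u_{m-1}+O(\eta).$$
Taking $m=M$ gives $u_M\to0$, which is part (a). Iterating with $\theta=1/2$ gives
$$u_{M+k}\le2^{-k}+O(\eta)\qquad(0\le k\le n).\tag{3}$$

### Global rigidity, sparse regime

Let $G=G_{M+3d}$. Conditional on any value $\deg v\le3d$, the graph $G-v$ is uniform with at least $M$ edges. The rank of the rigidity matroid on $n-1$ vertices is $M-d$. By (3), $G-v$ is flexible with probability at most $2^{-d}+O(n^{-4})$. A union bound and (F3) finish the proof.

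### Global rigidity, dense regime

Put $\kappa(G)=\dim K(G)-r$.

**Claim.** There is a constant $a_1>0$ such that, whp, every $G'\supseteq G_M$ has $\kappa(G')=0$ or $\kappa(G')\ge a_1n$.

*Proof.* Put $\varepsilon=(1-\pi)/8$. By [22], $h$ polynomials of degree at most two in $k$ variables have at most $\binom{2h+k}k$ zero patterns. So $n\times n$ matrices of rank at most $\gamma n$ have $\exp(O(\gamma\log(1/\gamma))n^2)$ zero patterns.

A fixed set of at most $M+\varepsilon n^2$ pairs contains $G_M$ with probability $e^{-\Omega(n^2)}$. Thus for a small fixed $\gamma$, whp every symmetric matrix of rank at most $\gamma n$ that vanishes on $G_M$ vanishes on more than $M+\varepsilon n^2$ pairs. Assume this, (D), and Proposition 8 for $G_M$ in dimension $d+1$.

Suppose $\kappa(G')>0$. By (F2), a generic realization $x$ of $G'$ has an equivalent noncongruent realization $x'$. Put
$$N_{vw}=|x'_v-x'_w|^2-|x_v-x_w|^2 .$$
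The graph of zeros of $N$ contains $G_M$ and is not globally $d$-rigid. By (F3) it is not $(d+1)$-rigid, so it has fewer than $M+\varepsilon n^2$ edges. Hence $L=\operatorname{rank}N>\gamma n$.

Take $P=(\mathbf 1,x)$. By (F2), $\operatorname{col}N\subseteq K(G')+\langle z\rangle$, where $z_v=|x'_v|^2-|x_v|^2$. So $i=i(N)\le\kappa(G')+1$. After a generic scaling of the vertices, Lemma 5 gives
$$(1-i/L)(n-r-i)\le\big((1-\rho)^2+o(1)\big)n .$$
Since $n-r=(1-\rho+o(1))n$, this forces $i=\Omega(n)$. ∎

Call an edge $e$ of $G$ *pivotal* if $\kappa(G)=0$ and $\kappa(G-e)\ge a_1n$. We show that if $F$ is a set of pivotal edges and $G-F$ is rigid, then $|F|\le1/a_1$.

For each $e\in F$, choose a stress $\Omega_e$ of $G-F+e$ that is nonzero on $e$. Suppose $\sum_{f\in F}y_f\in\operatorname{col}P$, with $y_f\in K(G-f)$. Applying $\Omega_e$ gives $\Omega_ey_e=0$. The stresses of $G$ are spanned by $\Omega_e$ and those of $G-e$, so $y_e\in K(G)=\operatorname{col}P$. Thus the spaces $K(G-e)/\operatorname{col}P$ are independent, and the bound follows.

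Fix an integer $h>1/a_1$, and let $X_m$ count the pivotal edges of $G_m$. If the last $h$ edges are all pivotal in $G_m$, then $G_{m-h}$ is flexible. Hence
$$u_{m-h}\ge\mathbb E\big[((X_m-h)_+/m)^h\big].$$
Jensen's inequality gives
$$\Pr(e_m\text{ is pivotal in }G_m)=\mathbb EX_m/m\le h/m+u_{m-h}^{1/h}.$$
By (3), these probabilities sum to $o(1)$ over $M+\log n<m\le M+n$.

By part (a) in dimension $d+1$ and (F3), whp $G_{M+n}$ is globally $d$-rigid. By the Claim, whp the edge that first creates global rigidity is pivotal. So whp this edge arrives by time $M+\lceil\log n\rceil$. ∎

## 5. The nearly complete regime

Put $t=n-d-1$, so that $M_d=\binom n2-\binom{t+1}2$.

**Proposition 13.** Let $t\ge30$. Suppose the complement $F$ of $G$ has maximum degree at most $t/30$. If $e(F)\le\binom{t+1}2$, then $G$ is $d$-rigid. If $e(F)<\binom{t+1}2$, then $G$ is globally $d$-rigid.

*Proof.* The space $D=(\operatorname{col}P)^\perp$ is a generic $t$-space. A nontrivial flex gives a nonzero symmetric $N$, supported on $F$, with $N|_D=0$.

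Suppose instead that $e(F)<\binom{t+1}2$ and $y\in K(G)\setminus\operatorname{col}P$. Lemma 4 gives $N=yy^T-N(Q)$, supported on $F$, with $N|_D$ of rank one and $\operatorname{col}N\subseteq K(G)$. Since $G$ has a nonzero stress, $i(N)<t$.

We exclude both possibilities. Put $L=\operatorname{rank}N$ and $i=i(N)$. The diagonal of $N$ is zero, so $L\ge2$. The image of $D$ in $\mathbb R^n/\ker N$ has a radical of dimension at least $i-1$. Hence $i\le(L+1)/2$, and so $i\le2L/3$.

A symmetric matrix of rank $L$ is determined by $L$ suitable rows. Up to scaling, the possible $N$ therefore form a family of dimension less than
$$\min\Big\{Lt/30,\ \binom{t+1}2\Big\}.$$

Now fix $N$. Having an image of dimension $i$ imposes $(t-i)(L-i)$ conditions on $D$. Having a radical of dimension $k$ in that image imposes a further $\binom{k+1}2$. So the possible $D$ have codimension at least
$$c(N)=(t-i)(L-i)+\binom i2.$$

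- If $L\le3t$ and $i\le t/2$, then $c(N)\ge Lt/6$.
- If $L\le3t$ and $i>t/2$, then $c(N)\ge t^2/10\ge Lt/30$.
- If $L>3t$ and $i<t$, then $c(N)\ge2t(t-i)+\binom i2\ge\binom{t+1}2$.
- If $i=t$, then $N|_D=0$, and the codimension is $\binom{t+1}2$.

In every case the codimension exceeds the dimension of the family, so $D$ is not generic. ∎

In particular, complements of graphs of maximum degree $o(n)$ are $(1-o(1))n$-rigid, as conjectured in [10].

If $t\to\infty$ and $t=o(n)$, a random graph with at most $\binom{t+1}2$ edges whp has maximum degree at most $t/30$. So Proposition 13 applies.

If $t$ is bounded, then $F$ is whp a matching. Stresses correspond to symmetric $t\times t$ matrices $C$ with $a_v^TCa_w=0$ for $vw\in F$, where the $a_v$ are the rows of a generic basis matrix of $D$. For a matching with at most $\binom{t+1}2$ edges, these equations are independent. This proves (a). With $\binom{t+1}2-1$ edges, specialize to orthogonal pairs whose symmetric products span the traceless matrices. The solution is then $C=I$ up to scale, so the generic solution is nonsingular. By (F2) this proves (b), and completes Theorem 2. ∎

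## 6. Proof of Theorem 3

Put $c=np$. For $c\le2$ the 3-core is whp empty, and there is nothing to prove. By passing to subsequences, we may treat two cases.

- **Case I:** $c$ converges to a constant, also denoted $c$, and $d\ge2$ is fixed.
- **Case II:** $c\to\infty$ and $d=c/2+O(1)$.

We check at the end that these values of $d$ suffice.

Let $H$ be the union of the $d$-circuits of $G$, and write $K=K(G)$. Let $A(G)$ be a largest clique of $\operatorname{cl}(G)$, chosen by a rule depending only on the closure. Write $A=A(G)$. Let $\mathcal N(v)$ be the neighbourhood of $v$, and put
$$\mathcal N^*(v)=\mathcal N(v)\cap A(G-v).$$

In this section, $\varepsilon>0$ is a small absolute constant that may decrease from line to line. A random set of vertices or edges is *negligible* if its expected size is $O(n^{1-\varepsilon})$. All degrees are at most $\log^2n$, except with superpolynomially small probability.

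### Step 1: kernel vectors have large support

Put $\beta=10^{-5}c^{-6}$. With probability $1-O(n^{-\varepsilon})$, every nonempty set of $k\le\beta n$ vertices spans fewer than $6k/5$ edges. Indeed, the union bound is at most
$$\sum_{4\le k\le\beta n}\big(3.2\,c^{6/5}(k/n)^{1/5}\big)^k.$$
On this event, a nonempty $H$ has more than $\beta n$ vertices. Moreover:

**(4)** *If $y\in K$ is nonzero on at most $\beta n/3$ vertices of $H$, then $y$ vanishes on $V(H)$.*

To prove this, let $B\ne\emptyset$ be the support of $y$ in $V(H)$. Let $B'$ be the set of its $H$-neighbours outside $B$. Some stress $\Omega$ is nonzero on every edge of $H$. Since $\Omega y=0$, every vertex of $B'$ has at least two neighbours in $B$.

If $|B'|\ge2|B|$, we find $3|B|$ vertices spanning at least $4|B|$ edges. Otherwise $|B\cup B'|\le\beta n$, and this set spans at least
$$\max\{\tfrac32|B|+|B'|,\ 2|B'|\}\ge\tfrac65|B\cup B'|$$
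edges. Both are impossible.

### Step 2: the closure is essentially one stable clique

We prove that, for every vertex $v$,
$$\mathbb E\Big|\operatorname{cl}(G)\setminus\binom A2\Big|=O(n^{2-\varepsilon}),\qquad\mathbb E|A\,\triangle\,A(G-v)|=O(n^{1-\varepsilon}).\tag{5}$$

First, every closed graph has a vertex of degree less than $3(d+1)^2$ or a vertex whose neighbourhood is a clique. This is Villányi's argument [25]. Suppose not, and add the vertices in random order. A vertex with more than $d$ earlier neighbours raises the rank by at least $d$. If two of those neighbours are nonadjacent, a 1-extension shows that it raises the rank by at least $d+1$. Its expected contribution is therefore at least
$$d+\frac13-\frac{(d+1)^2}{\deg v+1}>d.$$
This cannot hold for every vertex.

Removing such vertices successively shows that all but $n^{1.9}$ pairs of a closed graph lie in cliques of size at least $n^{0.9}$.

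Generate $G$ by adding random edges to $G^-=G(n,p(1-n^{-0.6}))$. The laws of $G^-$ and $G$ have total variation distance $O(n^{-0.09})$. So
$$\mathbb E|\operatorname{cl}(G)\setminus\operatorname{cl}(G^-)|=O(n^{1.91}).\tag{6}$$

Distinct maximal cliques of $\operatorname{cl}(G^-)$ share fewer than $d$ vertices, so $O(n^{0.1})$ of them have size at least $n^{0.9}$. Each pair is added with probability at least $n^{-1.6}$. Except with superpolynomially small probability, any two of these cliques are joined by $\binom{d+1}2$ disjoint added edges. By (F4) they merge in $\operatorname{cl}(G)$. Together with (6), this gives the first estimate in (5).

Next, start from $J=G^--v$ and insert the added edges avoiding $v$ one at a time. The quantity $\operatorname{rk}(J\cup G^-)-\operatorname{rk}J$ starts at most $\deg v$ and never increases. It drops whenever the new edge lies in $\operatorname{cl}(G^-)\setminus\operatorname{cl}(J)$.

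There are $\Omega(n^{0.4})$ insertions and at most $\log^2n$ drops. So, except with superpolynomially small probability, $|\operatorname{cl}(G^-)\setminus\operatorname{cl}(G-v)|\le n^{1.9}$. Combine this with (6), and with the first estimate for both $G$ and $G-v$. The pair sets of $A$ and $A(G-v)$ then differ by $O(n^{2-\varepsilon})$ in expectation. This gives the second estimate.

### Step 3: a local description of $H$

For every vertex $v$:

**(7)** *$K$ is linear on $\{v\}\cup\mathcal N^*(v)$. If $|\mathcal N^*(v)|>d$, then all edges from $v$ to $\mathcal N^*(v)$ lie in $H$.*

Indeed, take $d+1$ vertices of $\mathcal N^*(v)$, and let $\lambda$ be the linear dependency among their rows of $P$ and $P_v$. Then $\lambda\lambda^T$ is a stress of the clique on these $d+2$ vertices. The pairs avoiding $v$ lie in $\operatorname{cl}(G-v)$, so we can eliminate the non-edges without changing row $v$. This gives a stress of $G$ whose row $v$ is $\lambda_v\lambda$, and (7) follows.

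Next:

**(8)** *The set of vertices $v\notin A$ with $|\mathcal N^*(v)|\ge d$ is negligible.*

For such a vertex, $A(G-v)\cup\{v\}$ is a clique of $\operatorname{cl}(G)$ sharing fewer than $d$ vertices with $A$. By (5), outside an event of probability $O(n^{-\varepsilon})$, this forces $|A(G-v)|\le n^{1-\varepsilon}$. The edges at $v$ are independent of $G-v$, so $v$ has a neighbour in such a set with probability at most $cn^{-\varepsilon}$.

For any set $X(G)$ of ordered pairs, independence of the edges gives
$$\mathbb E\,\#\{(v,w):vw\in G,\ (v,w)\in X(G-vw)\}\le\frac p{1-p}\,\mathbb E|X(G)|.$$
Apply this to the exceptional pairs in (5) and (8). Outside a negligible set, every edge $vw$ satisfies the following in both orientations:
$$\begin{aligned}
vw\in H&\iff v,w\in A(G-vw),\\
w\in A(G-vw)&\iff w\in\mathcal N^*(v),\\
|\mathcal N^*(v)\setminus\{w\}|\ge d&\implies v\in\mathcal N^*(w).
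\end{aligned}\tag{9}$$
Together with (7), this gives:

**(10)** *Outside a negligible set of vertices, $v\in V(H)$ if and only if $|\mathcal N^*(v)|>d$, and in that case its $H$-neighbourhood is $\mathcal N^*(v)$.*

By (8) and (10), $V(H)\setminus A$ is negligible. If $H\neq\emptyset$, subtract a trivial flex from any given flex so that it vanishes on $A$. By Lemma 4 and (4), it then vanishes on $V(H)$. Maximality of $A$ now gives $V(H)\subseteq A$, with probability $1-O(n^{-\varepsilon})$.

Adding a random non-edge $e$ changes the law of $G$ by $O(n^{-1/2})$ in total variation. Thus whp the same inclusion holds in $G+e$ for all but $O(n^{2-\varepsilon})$ non-edges $e$. If such an $e$ lies inside $A$, then $A(G+e)=A$ and a circuit through $e$ lies inside $A$. Hence $e\in\operatorname{cl}(G[A])$.

A set containing a fraction $\theta$ of the pairs of a clique has at least a fraction $\theta$ of its rank, as one sees by intersecting it with a randomly permuted basis. So whp
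$$|A|\ge\beta n\ \implies\ e(G[A])\ge(1-o(1))\,d|A|.\tag{11}$$
Whp the hypothesis of (11) holds whenever $H\ne\emptyset$.

### Step 4: comparison with a core

We choose a fixed set $V_0$ of $\lfloor\delta n\rfloor$ vertices and a core $C_1$ of $G-V_0$. We show that whp, if $H\ne\emptyset$, the following hold.

(i) $C_1$ is $(d+1)$-connected, has $\Omega(n)$ vertices, and satisfies $|V(H)\setminus V(C_1)|+\delta n\le\beta n/3$.

(ii) $K$ is linear on $\{v\}\cup(\mathcal N(v)\cap V(C_1))$ for all $v$ outside a set $Z$ of size at most $\zeta n$.

In Case I, $\delta$ will be a small constant and $\zeta=o(1)$. In Case II, $\delta=d^{-7}$ and $\zeta=n^{-\varepsilon}$.

We use two results of Łuczak [18]. For fixed $k\ge3$, whp the $k$-core is empty or $k$-connected. If $c\to\infty$ and $k<c-c^{3/4}$, then whp the $k$-core is $k$-connected and misses at most $n\exp(-c^{1/4})$ vertices.

**Case I.** Let $\psi(x)=\Pr(\operatorname{Po}(x)\ge d)$. We use the following standard facts [21]; see also [19, §1].

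The function $x/\psi(x)$ has a unique minimum $\gamma_d$, at a point $x^*$, and increases after it. For $c>\gamma_d$, let $x>x^*$ solve $x/\psi(x)=c$. Then the $(d+1)$-core $C$ whp has
$$\big(\Pr(\operatorname{Po}(x)>d)+o(1)\big)n\ \text{ vertices and }\ \big(x\psi(x)/2+o(1)\big)n\ \text{ edges}.$$
The function $\mu(x)=\mathbb E[\operatorname{Po}(x)\mid\operatorname{Po}(x)>d]$ is increasing, and $\mu(x^*)<2d$.

Pass to a subsequence along which $|A|/n$ converges in law to a random variable $\alpha$. We compute limiting expectations conditional on $\alpha$, where $\alpha>0$. Formally, we multiply by continuous test functions of $|A|/n$. By (5), deleting a random vertex or edge changes $|A|/n$ by $o(1)$ in probability, so such deletions do not affect these limits.

Put $x=c\alpha$. Since $\mathcal N(v)$ is independent of $G-v$, the limiting law of $|\mathcal N^*(v)|$ is $\operatorname{Po}(x)$. The mean of $2e(H)/n$ is $c\alpha^2$ by (9), and is $x\psi(x)$ by (10). Therefore
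$$\alpha=\psi(x).$$

The set $\{v:|\mathcal N^*(v)|\ge d\}$ thus has mean size $(\alpha+o(1))n$. By (8), it agrees with $A$ up to $o(n)$ vertices.

Consider $\sum_{v\in A}|\mathcal N^*(v)|$. By (9), with $o(n)$ exceptions, it counts each edge of $G[A]$ at least once and each edge of $H$ twice. Using (10),
$$e(G[A])+e(H)\le2e(H)+d\big(|A|-|V(H)|\big)+o(n).$$
With (11), this gives $e(H)\ge d|V(H)|-o(n)$. Hence $\mu(x)\ge2d$ and $x>x^*$.

So $c=x/\psi(x)>\gamma_d$, and $H\subseteq C$ has the same limiting mean edge count as $C$. It follows that whp a nonempty $H$ misses only $o(n)$ edges of $C$.

Let $C_1$ be the $(d+1)$-core of $G-V_0$. For small $\delta$, continuity of the core size and [18] give (i). If $v$ has more than $d$ neighbours in $C_1$, the corresponding edges lie in $C$. Hence (7) and (10) give (ii). For vertices with at most $d$ such neighbours, (ii) is automatic.

**Case II.** Whp every set $B$ spans at most $d|B|^2/n+o(dn)$ edges. Also, whp every nonempty $B$ of size at most $n/100$ spans fewer than $d|B|/4$ edges. By (11), if $H\neq\emptyset$ then $|A|=(1-o(1))n$. By (5), all but $n^{1-\varepsilon}$ vertices $v$ then have $|A(G-v)|\ge0.99n$.

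Let $C_1$ be the $\lceil3d/2\rceil$-core of $G-V_0$. Łuczak's theorem gives (i). For $v$ as above, put
$$B=V(C_1)\setminus\big(A(G-v)\cup\{v\}\big).$$
Each vertex of $B$ has at most $d-1$ neighbours in $A(G-v)$, and hence at least $d/2$ in $B$. Since $|B|\le n/100$, the set $B$ is empty. Now (7) gives (ii).

### Step 5: the kernel is linear on $H$

By Lovász, Saks and Schrijver [17], an $r$-connected graph on $k$ vertices has vectors in $\mathbb R^{k-r}$, any $k-r$ of them independent, such that nonadjacent vertices receive orthogonal vectors. Apply this to $C_1$.

The Gram matrix has corank $r$. Its kernel is $\operatorname{col}P_0$, where any $r$ rows of $P_0$ are independent. Its row $v$ is a dependency among the rows of $P_0$ on the closed neighbourhood of $v$. Each such dependency deforms continuously as $P_0$ moves to a nearby generic $P$, and their joint rank does not drop. (This is the idea of [7].)

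Consequently, for any set $Z$, the vectors on $V(C_1)$ that are linear on the closed neighbourhood of every vertex of $C_1-Z$ form a space of dimension at most $r+|Z|$.

Condition on $G-V_0$, and fix $Z$ with $|Z|\le\zeta n$. Starting from this space, expose the vertices $v\in V_0\setminus Z$ in turn. For each one, impose linearity on $\mathcal N(v)\cap V(C_1)$.

Suppose a surviving vector $y$ differs from every linear vector on more than $\delta n$ vertices. With probability bounded away from zero, the next vertex has at least $r+1$ neighbours in $C_1$. Choose $r+1$ of them in random order. The first $r$ determine a linear vector, and $y$ disagrees with it at the last with probability at least $\delta$. So the dimension drops with probability $\Omega(\delta)$.

Since $r+\zeta n=o(\delta^2n)$, such a vector survives to the end with probability $e^{-\Omega(\delta^2n)}$. There are only $e^{o(\delta^2n)}$ choices of $Z$. So whp no such vector survives for any $Z$.

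By (ii), every $y\in K$ therefore agrees with a linear vector on all but $\delta n$ vertices of $C_1$. By (i) and (4), the two agree on all of $V(H)$. The graphs $G$ and $H$ have the same stresses, so (F2) shows that $H$ is globally $d$-rigid.

### The relevant dimensions

For bounded $c$, the $(d+1)$-core is whp empty once $d$ is a large constant. So only boundedly many $d$ matter.

For $c\to\infty$, put $d_0=\lfloor c/2-0.1\rfloor$. Whp $e(G)=cn/2+o(n)>d_0n$, so $G$ is $d_0$-dependent. If $G$ were dependent in dimension $d=d_0+2$, Step 4 would give a clique in its closure on at least $(1-2d^{-7})n$ vertices. This would force $e(G)\ge dn-o(n)$, which is false. So only $d_0$ and $d_0+1$ matter. ∎

## 7. Proof of Theorem 1

Suppose first that $np\le250\log n$. If $\operatorname{gcr}(G)\le4$, equality holds by [1]. Otherwise it follows whp from Theorem 3, (F1) and Uhler's bound.

Now suppose $np\ge250\log n$. Pass to a subsequence on which $p$ converges. Condition on $m=e(G)$, and define $d$ by $M_d<m\le M_{d+1}$. Whp $d\ge100\log n$. Theorem 2(a) shows that $G$ is whp $(d+1)$-independent; this is automatic when $d+1=n-1$.

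Moreover, whp $m\ge M_d+k$, with $k$ as in Theorem 2(b). If $p\to1$, then $k=1$ and there is nothing to prove. Otherwise, consecutive values of $M_d$ in the relevant range are $\Theta(n)$ apart. The binomial variable $m$ has standard deviation $\Theta(n\sqrt p)$ and point probabilities $O(1/(n\sqrt p))$, while $k=o(n\sqrt p)$. So $m$ lands in one of the intervals $(M_d,M_d+k)$ with probability $o(1)$.

Thus $G$ is whp globally $d$-rigid. By (F1),
$$d+2\le\operatorname{mlt}(G)\le\operatorname{gcr}(G)\le d+2.$$
Finally, $n-d-2$ is the largest integer $t$ with $\binom{t+1}2\le\bar e$. Solving for $d+2$ gives the stated formula. ∎
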